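\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\rank}{rank}

\title{Donaldson invariants and the size of spin symplectic fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the exact fillings of any closed contact $3$-manifold satisfy $7\chi+11\sigma\geq -C$, and that the ratio of the two coefficients is optimal. As an application, the exact fillings with $c_1=0$ have bounded Betti numbers. This removes, for exact fillings, the KO-theoretic hypothesis from a finiteness theorem of Iida and Taniguchi. We also show that no such bound holds for non-exact fillings of $\Sigma(2,3,13)$. The main step is a calculation of the leading term of the Donaldson series of a symplectic $4$-manifold.
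\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main theorems}
A basic problem in contact topology is to decide how large a symplectic filling of a given contact $3$-manifold $(Y,\xi)$ can be. Stipsicz \cite{St03} proved that $2\chi+3\sigma$ is bounded below on the Stein fillings of $(Y,\xi)$, while Baykur and Van Horn-Morris \cite{BV15} showed that $\chi$ can be unbounded. Upper bounds for Betti numbers have been obtained for special $(Y,\xi)$. Fillings of L-spaces have $b^+=0$ \cite{OS04}, and Li, Mak and Yasui \cite{LMY17} bounded the exact fillings of contact manifolds with a Calabi-Yau or uniruled cap.

When the $Spin^c$ structure $\s_\om$ of the filling is spin, $Pin(2)$-symmetry becomes available. F.~Lin \cite{L20} used it for rational homology spheres whose reduced monopole Floer homology has rank one. Iida and Taniguchi \cite[Theorem 1.4]{IT} used their Floer homotopy contact invariant to prove the following. Let $Y$ be a rational homology sphere, and suppose that a certain homomorphism defined on a $Pin(2)$-equivariant KO-group of $SWF(-Y,\s_\xi)$ is injective modulo $2$. Then $b^+(X)\leq3$ for every symplectic filling $X$ with $b_1(X)=0$ and $\s_\om$ spin.

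In this paper, we ask what survives with no hypothesis on $(Y,\xi)$. The Milnor fibers of Brieskorn singularities show that a bound must then depend on $(Y,\xi)$. We prove that such a bound always exists for exact fillings, and that it can fail otherwise.

All contact $3$-manifolds are closed, connected and cooriented, and all fillings are connected. A filling is \emph{exact} if $\om=d\lambda$ for a global $1$-form $\lambda$ which restricts to a contact form for $\xi$. Stein fillings are exact.

\begin{thm}\label{main}
For every contact $3$-manifold $(Y,\xi)$ there is a constant $C$ such that every exact filling $X$ of $(Y,\xi)$ satisfies
\[
7\chi(X)+11\sigma(X)\geq 4b_3(X)-C.
\]
\end{thm}

This implies Stipsicz's inequality. It also gives the following bound, with no assumption on Floer theory, on $b_1(Y)$ or on $b_1(X)$.

\begin{thm}\label{spin}
Let $(Y,\xi)$ be a contact $3$-manifold. Its exact fillings with torsion first Chern class, and in particular those with $\s_\om$ spin, have uniformly bounded Betti numbers. More generally, if $c_1(\xi)$ is torsion, then there is a constant $B$ such that every exact filling satisfies
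\[
b^+(X)+b_1(X)\leq 2c_1(X)^2+B.
\]
\end{thm}

Both inequalities are sharp, already for Stein fillings.

\begin{thm}\label{sharp}
There is a contact rational homology sphere with Stein fillings $X_m$, indexed by an infinite set of positive integers $m$, such that
\[
\chi(X_m)=11m+O(1),\qquad \sigma(X_m)=-7m+O(1).
\]
Hence neither the coefficient $7$ in Theorem \ref{main} nor the coefficient $2$ in Theorem \ref{spin} can be lowered.
\end{thm}

The upper bounds come from instantons. For a compact oriented $4$-manifold $M$, put
\[
c(M):=-\tfrac14\bigl(7\chi(M)+11\sigma(M)\bigr).
\]
This is additive under gluing along closed $3$-manifolds, and it equals $\chi_h-c_1^2$ for a closed almost complex manifold. We write $\D^w_Z$ for the Donaldson series, which is reviewed in Section \ref{pre}.

\begin{thm}\label{leading}
Let $(Z,\om)$ be a closed symplectic $4$-manifold with $b^+>1$ which has Donaldson simple type, and let $K\in H^2(Z;\R)$ be its canonical class. Then
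\[
e^{-h^2/2}\,\D^0_Z(h)=\pm2^{2-c(Z)}e^{K\cdot h}+\sum_Lp_L(h)e^{L\cdot h},
\]
where the $p_L$ are polynomials and $L$ runs over finitely many classes in $H^2(Z;\R)$ with $L\cdot[\om]<K\cdot[\om]$.
\end{thm}

This is the leading term of Witten's conjecture \cite{W94}. For $b_1=0$, Sivek \cite{Si15} proved that $K$ is the unique maximal basic class. What we need is the exact value of its coefficient. We find it from fiber sums, as Kronheimer--Mrowka \cite{KM04} and Sivek did for non-vanishing, together with Auroux's stable classification of Lefschetz fibrations \cite{Au05}. Theorem \ref{main} then follows because $2^{2-c(Z)}$ is a count of instantons and has bounded denominator.

The role of $c(Z)$ was suggested by the superconformal simple type conjecture of Mari\~no, Moore and Peradze \cite{MMP99}. That conjecture and Witten's have been proved for projective surfaces \cite{GNY11}. Much more general cases have been deduced from the $SO(3)$-monopole cobordism under hypotheses on gluing \cite{FKLM99,FL19}. We use none of these results.

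\subsection{Non-exact fillings}
Fiber sums with elliptic surfaces are a standard source of large non-exact fillings, but they change $c_1$. We show that the change can be cancelled.

\begin{thm}\label{counter}
Let $r\geq13$ be prime to $6$, and let $M$ be the Milnor fiber of $x^2+y^3+z^r$. For every $n\geq1$, the Milnor fillable contact structure on $\Sigma(2,3,r)$ has a simply connected strong filling $M_n$ such that $\s_\om$ is spin and
\[
b^+(M_n)=b^+(M)+4n.
\]
\end{thm}

Thus exactness cannot be dropped from Theorem \ref{spin}, and the theorem of \cite{IT} becomes false without its hypothesis, whatever constant replaces $3$. On the other hand, a symmetry of $\xi$ restores finiteness. Let $\bar\xi$ denote $\xi$ with the opposite coorientation.

\begin{thm}\label{conjugate}
Let $(Y,\xi)$ be a contact rational homology sphere such that $\xi$ is isotopic to $\bar\xi$. Then the weak symplectic fillings of $(Y,\xi)$ with torsion first Chern class have uniformly bounded Betti numbers.
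\end{thm}

\subsection{Conjecture}
We do not determine the best additive constants. In particular, when the hypothesis of \cite{IT} holds, our theorems do not recover the value $3$. For the examples above, we expect the following.

\begin{conj}
Among the exact fillings with $\s_\om$ spin of the Milnor fillable contact structure on $\Sigma(2,3,r)$, the Milnor fiber has the largest $b^+$.
\end{conj}

\subsection{Outline}
Section \ref{pre} collects the results that we quote. In Section \ref{lead}, we prove Theorem \ref{leading}. In Section \ref{div}, we prove a divisibility property of instanton cobordism maps and deduce an inequality for closed symplectic manifolds. The theorems on fillings are proved in Section \ref{app}.

\section{Preliminaries}\label{pre}

\subsection{Donaldson series}
Let $Z$ be a closed connected oriented $4$-manifold with $b^+>1$, and let $w\in H^2(Z;\Z)$. The Donaldson invariant $D^w_Z$ is a linear function on
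\[
\mathbb{A}(Z)=\operatorname{Sym}(H_0\oplus H_2)\otimes\Lambda H_1.
\]
We always use the determinant-one gauge group, and we identify classes with their Poincar\'e duals. Let $x$ be the class of a point. The manifold has \emph{simple type} if $D^w_Z((x^2-4)z)=0$ for all $z$ and $w$. We put
\[
\D^w_Z(h):=D^w_Z\bigl((1+x/2)e^h\bigr),\qquad \Phi_Z(h):=e^{-h^2/2}\,\D^0_Z(h).
\]
We use the following facts. The first two have no restriction on $b_1$.
\begin{itemize}
\item[(D1)] If the simple type relation holds for one $w$, then it holds for all $w$. In that case $\Phi_Z(h)=\sum_Lp_L(h)e^{L\cdot h}$, a finite sum over distinct classes $L\in H^2(Z;\R)$ with non-zero polynomials $p_L$. This is \cite[Theorems 5 and 6]{Mu00}, which extends the structure theorem of \cite{KM95}.
\item[(D2)] Suppose that $Z$ has simple type and that $h\in H_2(Z;\Z)$ has $m=h^2>0$. Let $\widehat Z$ be the blow-up at $m$ points, and put $\widehat h=h-e_1-\dots-e_m$. The blow-up formula (\cite{FS96}, see also \cite[Section 3]{Mu00}) gives
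\[
\D^{e_1}_{\widehat Z}(t\widehat h)=\pm\Phi_Z(th)\sinh t\,\cosh^{m-1}t.
\]
\item[(D3)] For $n\geq2$, the elliptic surface $E(n)$ has simple type and $\Phi_{E(n)}(h)=\pm\sinh^{n-2}(F\cdot h)$, where $F$ is the fiber \cite{FS95,KM95}.
\end{itemize}

\subsection{Instanton Floer homology of $S^1\times\Sigma$}
Let $\Sigma$ be a closed connected surface of genus $g\geq1$. Equip $S^1\times\Sigma$ with the pull-back of a line bundle of degree one on $\Sigma$. Let $I_g$ be its integral instanton Floer homology modulo torsion \cite{Do02}. This is a lattice of finite rank, and there are commuting operators $\mu(\Sigma)$ and $\mu(x)$ on $I_g\otimes\Q$.

\begin{thm}[Mu\~noz \cite{Mu99}; see {\cite[Propositions 7.1 and 7.4]{KM10}}]\label{eigen}
The simultaneous eigenvalues of $(\mu(\Sigma),\mu(x))$ are $(2k\,i^j,2(-1)^j)$ for $0\leq k\leq g-1$ and $0\leq j\leq3$. The generalized eigenspace for $(2g-2,2)$ is one-dimensional.
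\end{thm}

We call this eigenspace the \emph{top line}. The lattice $I_1$ has rank two, so $\mu(x)^2=4$ on it.

Now let $g\geq2$. A \emph{triple} $(M,\Sigma,w)$ consists of a closed connected oriented $4$-manifold, an embedded genus $g$ surface of square zero, and a class with $w\cdot\Sigma=1$. Choose a tubular neighborhood $U=D^2\times\Sigma$, and remove from $M$ two thin parallel tubes inside $U$. The result is a cobordism $M^\circ$ from $S^1\times\Sigma$ to itself. It induces an endomorphism $\Theta_M$ of $I_g$, defined up to sign, which commutes with $\mu(\Sigma)$ and $\mu(x)$. If $b^+(M)>1$, the gluing theorem \cite{Do02} gives
\begin{equation}\label{glue}
\D^w_M(t\Sigma)=\pm\bigl\langle v^*,(1+\mu(x)/2)\,e^{t\mu(\Sigma)}\,\Theta_Mv\bigr\rangle.
\end{equation}
Here $v\in I_g$ and $v^*\in I_g^*$ are the relative invariants of $D^2\times\Sigma$, which depend only on $g$.

\begin{defn}
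We denote by $\ve(M,\Sigma,w)$ the absolute value of the scalar by which $\Theta_M$ acts on the top line.
\end{defn}

A different trivialization over $U$ conjugates $\Theta_M$ by a map commuting with $\mu(\Sigma)$, so $\ve$ is an invariant of the triple. Every eigenvalue of $\mu(\Sigma)$ other than $2g-2$ has smaller real part. Thus \eqref{glue} gives a constant $\kappa_g\geq0$, depending only on $g$, such that
\begin{equation}\label{limit}
\lim_{t\to+\infty}e^{-(2g-2)t}\,\bigl|\D^w_M(t\Sigma)\bigr|=\kappa_g\,\ve(M,\Sigma,w)\qquad\text{if }b^+(M)>1.
\end{equation}

\subsection{Lefschetz fibrations}
Consider the mapping class group of a genus $g$ surface with one boundary component. By a \emph{relator} we mean a word $\cF$ in right-handed Dehn twists about non-separating curves whose product is a power $t_\partial^k$ of the boundary twist. It determines a Lefschetz fibration $M_\cF\to S^2$ with irreducible fibers and a section of square $-k$. Concatenation corresponds to fiber sum, so
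\[
\nu(\cF):=\bigl(\chi(M_\cF)+4g-4,\ \sigma(M_\cF),\ k\bigr)\in\Z^3
\]
is additive.

\begin{thm}[Auroux {\cite[Theorem 2 and Sections 4--5]{Au05}}]\label{auroux}
Let $g\geq3$. If $\nu(\cF)=\nu(\cF')$, then there is a relator $\cG$ such that $\cF\cG$ and $\cF'\cG$ are Hurwitz equivalent.
\end{thm}

\begin{thm}[Donaldson \cite{Do99}, Smith {\cite[Theorem 3.10]{Sm01}}]\label{pencil}
Let $(Z,\om)$ be a closed symplectic $4$-manifold with $[\om]$ integral. For arbitrarily large integers $d$, there is a Lefschetz pencil on $Z$ whose fibers are symplectic, irreducible and dual to $d[\om]$.
\end{thm}

Blowing up the base points of such a pencil gives a relator with $k=1$.

\section{The leading term of the Donaldson series}\label{lead}

\subsection{A multiplicative invariant}
For a relator $\cF$, we write $\ve(\cF):=\ve(M_\cF,\Sigma,w)$, where $\Sigma$ is a fiber and $w$ is dual to the section. It is unchanged by Hurwitz moves and by conjugation, since these do not change the triple. The cobordism $M_\cF^\circ$ is a Lefschetz fibration over an annulus, and concatenating relators stacks these cobordisms together with their sections. By the composition law,
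\begin{equation}\label{mult}
\ve(\cF\cF')=\ve(\cF)\,\ve(\cF').
\end{equation}

\begin{lem}\label{convert}
Let $Z$ be a symplectic manifold of simple type with $b^+>1$. Let $\cF$ be the relator of a pencil on $Z$ with irreducible symplectic fibers of genus $g\geq2$ in the class $h$. Then the following are equivalent:
\begin{itemize}
\item[(i)] $e^{-tK\cdot h}|\Phi_Z(th)|\to2^{2-c(Z)}$ as $t\to+\infty$;
\item[(ii)] $\kappa_g\ve(\cF)=2^{2-c(M_\cF)}$.
\end{itemize}
\end{lem}
\begin{proof}
Put $m=h^2$. Then $M_\cF=\widehat Z$, its fiber class is $\widehat h$, and its section is $e_1$. We have $2g-2=K\cdot h+m$ and $c(M_\cF)=c(Z)+m$. By (D2) and \eqref{limit}, the limit in (i) exists and equals $2^m\kappa_g\ve(\cF)$.
\end{proof}

\subsection{Calculation of the invariant}

\begin{prop}\label{value}
Let $g\equiv1\pmod{15}$ be sufficiently large. Then every genus $g$ relator with $k=1$ satisfies $\kappa_g\ve(\cF)=2^{2-c(M_\cF)}$.
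\end{prop}
\begin{proof}
\emph{Step 1: three examples.}
Realize $E(n)$ as a smooth Weierstrass model with section $s_0$. For $j\geq3$ and large $a$, the divisor $js_0+aF$ is very ample. Its genus $g$ satisfies
\[
g-1=j(a-1)-nj(j-1)/2.
\]
For $(n,j)=(2,3),(3,3),(3,5)$, the right side is $3(a-3)$, $3(a-4)$, $5(a-7)$. So each of the three cases gives a Lefschetz pencil of the prescribed genus $g$.

The vanishing cycles of such a pencil generate $H_1$ of the fiber, because $E(n)$ is simply connected. Their classes are conjugate up to sign under the monodromy \cite{La81}. Hence all of them are non-separating, and we obtain relators $\cE_1,\cE_2,\cE_3$ with $k=1$.

Since $K=(n-2)F$ and $c(E(n))=n$, fact (D3) gives condition (i) of Lemma \ref{convert}. Thus the proposition holds for the $\cE_i$. In particular, $\kappa_g\neq0$ and $\ve(\cE_i)\neq0$. The values of $(\chi_h,c_1^2)$ for the manifolds $M_{\cE_i}$ are
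\[
(2,\,2-2g),\qquad(3,\,5-2g),\qquad(3,\,7-2g).
\]
These points are not collinear, so the vectors $\nu(\cE_i)$ form a basis of $\Q^3$.

\emph{Step 2: $\ve(\cF)\neq0$ for every relator.}
Write $\cF=\tau_1\cdots\tau_l$. All non-separating twists are conjugate, so there is a conjugate $\cE^{(i)}$ of $\cE_1$ containing the letter $\tau_i$. Hurwitz moves can carry a letter to the left without changing it. Hence $\cE^{(1)}\cdots\cE^{(l)}$ is Hurwitz equivalent to $\cF\cF'$ for some word $\cF'$, and $\cF'$ is again a relator. By \eqref{mult},
\[
\ve(\cF)\ve(\cF')=\ve(\cE_1)^l\neq0.
\]

\emph{Step 3: linearity.}
The function $\ell=\log_2\ve$ is now defined and additive on relators. By Theorem \ref{auroux}, $\nu(\cF)=\nu(\cF')$ implies $\ell(\cF)=\ell(\cF')$.

Let $\cF$ have $k=1$, and write $\nu(\cF)=\sum r_i\nu(\cE_i)$ with $r_i\in\Q$. The last coordinate gives $\sum r_i=1$. Clearing denominators and moving the negative terms to the left, we obtain two products of relators with the same $\nu$. Therefore $\ell(\cF)=\sum r_i\ell(\cE_i)$. Since $\sum r_i=1$, we also have $c(M_\cF)=\sum r_ic(M_{\cE_i})$. It follows that
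\[
\log_2\kappa_g+\ell(\cF)=\sum r_i\bigl(2-c(M_{\cE_i})\bigr)=2-c(M_\cF).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{leading}]
Let $\mathcal U\subset H^2(Z;\R)$ be a neighborhood of $[\om]$ consisting of classes of symplectic forms with canonical class $K$. Let $u\in\mathcal U$ be rational. Apply Theorem \ref{pencil} to a positive multiple of $u$ which is $30$ times an integral class. The fiber class $h$ has $2g-2=h^2+K\cdot h$ divisible by $30$ and as large as we like. Proposition \ref{value} and Lemma \ref{convert} give, after rescaling $t$,
\begin{equation}\label{asym}
\lim_{t\to+\infty}e^{-tK\cdot u}\,|\Phi_Z(tu)|=2^{2-c(Z)}.
\end{equation}

Write $\Phi_Z=\sum p_Le^L$ as in (D1). Suppose that $p_L(u)\neq0$ for all $L$, and that $u$ takes distinct values on the distinct elements of the set formed by $K$ and the classes $L$. Such rational $u$ are dense in $\mathcal U$. For them, the term with the largest $L\cdot u$ dominates. By \eqref{asym}, this term has $L=K$, and $p_K(tu)=\pm2^{2-c(Z)}$ for all $t$.

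By density, $p_K$ is the constant $\pm2^{2-c(Z)}$. For $L\neq K$, the non-zero linear function $K-L$ is non-negative on the open set $\mathcal U$, so it is positive at $[\om]$.
\end{proof}

\section{Divisibility result}\label{div}

We use the familiar action of $H^1$ on instanton moduli spaces (compare \cite{AMR95}). It is needed only for the term $b_3(X)$ in Theorem \ref{main}.

\begin{prop}\label{divisible}
Let $(M,\Sigma,w)$ be a triple, and put $q=\rank H^1(M,\Sigma;\Z)$. Then $\Theta_M\in2^q\operatorname{End}(I_g)$.
\end{prop}
\begin{proof}
Attach cylindrical ends to $M^\circ$, and let $E=w\oplus\underline{\C}$. The entries of the chain map inducing $\Theta_M$ are signed counts of zero-dimensional moduli spaces of perturbed anti-self-dual connections on $\operatorname{ad}E$. These are taken modulo the determinant-one gauge group and have fixed irreducible limits. The perturbations can be supported on the ends and on collars of the boundary \cite[Section 3.7]{KM11}, and we take these collars inside $U$.

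An element of $H=H^1(M,U;\Z)\cong\Z^q$ is represented by a map $f:M\to S^1$ with $f|_U=1$. Put $g_f=\operatorname{diag}(f,1)$. This automorphism is the identity on the ends and on the collars, so it acts on each moduli space. If $[f]\in2H$, then $f=f_1^2$ with $f_1|_U=1$, and $g_f$ acts on $\operatorname{ad}E$ as $\operatorname{diag}(f_1,f_1^{-1})$ does. Hence $H/2H$ acts.

The action is free. Suppose that $\gamma=\gamma_0g_f$ fixes a connection $A$, where $\det\gamma_0=1$. On a distant slice of an end, $A$ is irreducible and $\det\gamma=1$, so $\gamma=\pm1$ there. The automorphism of $\operatorname{ad}E$ induced by $\gamma$ is parallel, so it is the identity everywhere. Thus $\gamma$ is a scalar function $f_1$ with $f_1^2=f$. On the connected set $U\cap M^\circ$ it is a constant $\pm1$, and therefore $[f]\in2H$.

The action preserves orientations. By excision, the sign of $g_f$ on the determinant line can be computed on the closed manifold $M$ with the bundle $w\oplus\underline{\C}$. There we argue as in \cite{Do87}. Choose a connection $A_0$ preserving the splitting. The segment from $A_0$ to $g_fA_0$ consists of such connections. Along it, the deformation operator is the sum of a fixed real operator, on which $g_f$ acts trivially, and a complex linear operator, on which $g_f$ acts complex linearly. So the sign is $+1$.

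Every entry of the chain map is therefore divisible by $2^q$. The chain groups are free, so the quotient by $2^q$ is again a chain map.
\end{proof}

\begin{thm}\label{closed}
For each $g\geq2$ there is a constant $C_g$ with the following property. Let $Z$ be a closed oriented $4$-manifold of simple type with $b^+>1$, and let $\Sigma\subset Z$ be a smooth connected surface of genus $g$ with $\Sigma^2>0$. Suppose that $[\Sigma]$ is a convex combination of classes of symplectic forms, all with the same real canonical class $K$. Then
\[
c(Z)+\Sigma^2+\rank H^1(Z,\Sigma;\Z)\leq C_g.
\]
\end{thm}
\begin{proof}
Put $m=\Sigma^2$, $q=\rank H^1(Z,\Sigma;\Z)$ and $\lambda=K\cdot\Sigma+m$. Applying Theorem \ref{leading} to each of the symplectic forms, we see that $L\cdot\Sigma<K\cdot\Sigma$ for every other class $L$ in $\Phi_Z$. Blow up $m$ points on $\Sigma$ to obtain a triple $(\widehat Z,\widehat\Sigma,e_1)$. By (D2),
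\[
\D^{e_1}_{\widehat Z}(t\widehat\Sigma)=\pm2^{2-c(Z)-m}e^{\lambda t}+o(e^{\lambda t})\qquad(t\to+\infty).
\]

By \eqref{glue}, the left side is an exponential polynomial whose exponents are eigenvalues of $\mu(\Sigma)$. An exponential polynomial which tends to zero as $t\to+\infty$ has only exponents with negative real part. Hence $\lambda$ is a real eigenvalue of $\mu(\Sigma)$, and comparing coefficients of $e^{\lambda t}$ gives
\[
2^{2-c(Z)-m}=\pm\bigl\langle v^*,(1+\mu(x)/2)\,\Pi_\lambda\,\Theta_{\widehat Z}\,v\bigr\rangle,
\]
where $\Pi_\lambda$ is the projection to the generalized eigenspace.

The real eigenvalues are finitely many integers, so the operators $(1+\mu(x)/2)\Pi_\lambda$ are rational. Let $N_g$ be a common denominator for them with respect to the lattice $I_g$. By Proposition \ref{divisible}, the positive number $2^{2-c(Z)-m}$ lies in $2^qN_g^{-1}\Z$. We can take $C_g=2+\log_2N_g$.
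\end{proof}

\begin{rem}
The constant is explicit when $\Sigma$ is symplectic, although we will not use this. In that case $\lambda=2g-2$, so $2^{2-c(Z)-m}=\kappa_g\ve(\widehat Z,\widehat\Sigma,e_1)$. A rational eigenvalue of an integer matrix is an integer, so $\ve\geq2^q$. The constant $2^{7g-9}$ in Mu\~noz's fiber sum formula \cite{Mu97} is $\kappa_g^{-1}$. Thus one can take $C_g=7(g-1)$ for symplectic $\Sigma$.
\end{rem}

\section{Applications to symplectic fillings}\label{app}

In this section, $S$ denotes a torus with one boundary component, and $a,b\subset S$ are simple closed curves meeting once.

\subsection{Upper bounds}

\begin{lem}\label{simple}
A closed oriented $4$-manifold $Z$ containing $S\times S$ has $b^+>1$ and is of simple type.
\end{lem}
\begin{proof}
The intersection form of $S\times S$ is a sum of two hyperbolic planes, so $b^+(Z)\geq2$. Let $c_k\subset S$ be a simple closed curve in the class $a+2kb$. The tori $T_k=a\times c_k$ have square zero and pair to $\pm1$ with $w=[b\times b]$.

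Let $z$ be a monomial in $x$ and classes of loops, and consider the polynomial
\[
h\mapsto D^w_Z\bigl((x^2-4)zh^d\bigr).
\]
An integral class $h$ with $h\cdot T_k=0$ is represented in the complement of $T_k$, and so is $z$. Splitting $Z$ along the boundary of a neighborhood of $T_k$ and using $\mu(x)^2=4$ on $I_1$, we see that the polynomial vanishes at $h$. It therefore vanishes on infinitely many distinct hyperplanes, and so it is zero. The lemma follows from (D1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first fix a cap. Join the Weinstein domain $S\times S$ to the convex end of a piece of the symplectization of $Y$ by a Weinstein $1$-handle. Then cap off the new convex boundary \cite{EH02,Ga02}. We obtain a connected concave filling $(P,\om_P)$ of $(Y,\xi)$ containing $S\times S$.

Let $\lambda_P$ be the Liouville form near $\partial P$, and let $\rho$ be a cut-off function equal to $1$ near $\partial P$. The form $\om_P-d(\rho\lambda_P)$ defines a class in $H^2(P,Y;\R)$. By adding to $\om_P$ a small closed form supported in the interior and then rescaling, we make this class integral. Represent its dual by a connected surface $\Sigma\subset P$ of genus $g\geq2$.

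Let $(X,d\lambda)$ be an exact filling. After multiplying $\lambda$ by a small constant, we can glue $X$ to $P$ through a piece of the symplectization. This gives a closed symplectic manifold $(Z,\om_Z)$. The form $\rho\lambda_P$ extends over the rest of $Z$ as a primitive of $\om_Z$. Hence $[\om_Z]=[\Sigma]$, and in particular $\Sigma^2>0$.

By Lemma \ref{simple}, Theorem \ref{closed} applies. The group $H^1(Z,P;\Z)=H^1(X,Y;\Z)$ has rank $b_3(X)$ and injects into $H^1(Z,\Sigma;\Z)$. Therefore
\begin{equation}\label{ineq}
c(X)+b_3(X)\leq C_g-\Sigma^2-c(P),
\end{equation}
and the right side does not depend on $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spin}]
If some filling has torsion $c_1$, then $c_1(\xi)$ is torsion. So assume the latter. Then $c_1(X)^2-2\chi(X)-3\sigma(X)=4d_3(\xi)$ is independent of $X$, and Theorem \ref{main} reads
\[
\chi(X)+\sigma(X)+4b_3(X)\leq4c_1(X)^2-16d_3(\xi)+C.
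\]
Let $b^0$ be the nullity of the intersection form of $X$. The exact sequence of $(X,Y)$ gives $b^0\leq b_1(Y)$ and $b_3\leq b_1\leq b_3+b_1(Y)$. Thus
\[
\chi+\sigma+4b_3=1-b_1+2b^++b^0+3b_3\geq1+2b^++2b_1-3b_1(Y).
\]
This proves the stated inequality. If $c_1(X)$ is torsion, then $b^+$, $b_1$, $b_3$ and $b^0$ are bounded. Since $2\chi+3\sigma$ is fixed, $b^-$ is bounded as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conjugate}]
Since $Y$ is a rational homology sphere, we can deform the filling $(X,\om)$ to a strong one \cite{OO99}. Then $(X,-\om)$ is a strong filling of $(Y,\bar\xi)$ with the same orientation. Using an isotopy in a collar, we turn $-\om$ into a strong filling $\om'$ of $(Y,\xi)$ with $[\om']=-[\om]$ and torsion first Chern class.

Let $P$ and $\Sigma$ be as above. For small $\delta>0$, we glue $\delta\om$ and $\delta\om'$ to $\om_P$, and obtain two symplectic forms on $Z=X\cup P$. In
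\[
H^2(Z;\R)=H^2(X;\R)\oplus H^2(P;\R),
\]
their classes are $(\pm\delta[\om],[\om_P])$, and both canonical classes are $(0,K_P)$. The average of the two classes is $[\Sigma]$. Theorem \ref{closed} therefore gives \eqref{ineq}, and we conclude as in the proof of Theorem \ref{spin}.
\end{proof}

\subsection{Stein fillings on the extremal line}
The large fillings of \cite{BV15} come from cancelling a power of one multitwist against a conjugate multitwist. We adapt this idea to two twists which are not conjugate, and cancel them with a round handle (compare \cite{Ad14}). The resulting fillings are analogues of the closed manifolds with $c_1^2=\chi_h-3$ in \cite{FS97}.

\begin{proof}[Proof of Theorem \ref{sharp}]
\emph{Step 1: Stein domains with varying boundary.}
Let $d\subset S$ be parallel to the boundary and disjoint from $a$. The relation $t_d=(t_at_b)^6$ shows that $\phi=t_b(t_at_b)^5$ equals $t_a^{-1}t_d$. Let $V_m$ be the Lefschetz fibration over the disk with fiber $S$ and word $\phi^m$. It is a Stein filling of the contact structure supported by the open book $(S,t_a^{-m}t_d^m)$ \cite{LP01,Pl04}, and $\chi(V_m)=11m-1$.

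Capping the fibers to tori changes the signature by at most one. For torus fibers, the word $t_a^m\phi^m$ describes the complement of a fiber in $E(m)$, which has signature $-8m$. The word $t_a^m$ describes a manifold of signature $1-m$. The defect in additivity of the signature is a value of Meyer's cocycle, which is bounded by $2$. Hence $\sigma(V_m)=-7m+O(1)$.

\emph{Step 2: a Legendrian link.}
The union of two pages in $\partial V_m$ is a convex surface divided by the binding. Fold it along a parallel copy of $a$ in one page \cite[Section 5.3]{Ho00}. This is a smooth isotopy which creates two new dividing curves parallel to $a$. Now $a\cup d$ misses the dividing set, and every component of its complement meets the dividing set. By the Legendrian realization principle \cite[Theorem 3.7]{Ho00}, the link $a\cup d$ can be made Legendrian, with contact framing equal to the page framing.

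\emph{Step 3: cancelling the twists.}
Orient $a$ and $d$. Attach a Weinstein $1$-handle with one foot on each of them, and then a Weinstein $2$-handle along the Legendrian connected sum through the $1$-handle. Call the resulting Stein domain $V_m'$.

The contact framing of the connected sum is the sum of the two contact framings plus one. So the $2$-handle is attached with the sum of the page framings. Its effect on $\partial V_m$, together with that of the $1$-handle, is to remove neighborhoods of $a$ and $d$ and to glue the two boundary tori. The gluing matches meridian with meridian and page longitude with page longitude.

Let $Y'$ be the result of the same operation on the open book $(S,\mathrm{id})$. Then $\partial V_m'$ is obtained from $Y'$ by $1/m$-surgery on a copy $a^*$ of $a$ and $(-1/m)$-surgery on a copy $d^*$ of $d$. These copies lie in a nearby page, and the coefficients refer to the page framings. The product annuli from $a$ to $a^*$ and from $d$ to $d^*$ join in $Y'$ to an embedded annulus with boundary $a^*\cup d^*$, which induces the page framings. The two surgeries cancel by twisting along this annulus. Thus $\partial V_m'\cong Y'$ as oriented manifolds for every $m$.

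\emph{Step 4: fixing the contact structure.}
The contact structures on $Y'$ obtained in this way are Stein fillable. So they are tight and have no Giroux torsion \cite{Ga06}. By Colin, Giroux and Honda \cite[Th\'eor\`eme 6]{CGH09}, a closed $3$-manifold carries only finitely many such contact structures up to diffeomorphism. Hence infinitely many $V_m'$ fill the same contact manifold.

Finally, attach Weinstein $2$-handles along a fixed Legendrian link representing a basis of $H_1(Y';\Q)$. This gives Stein fillings $X_m$ of a fixed contact rational homology sphere, with the stated $\chi$ and $\sigma$. They have $b_1=b_3=0$, $b^+=2m+O(1)$ and $c_1^2=m+O(1)$, which proves the last assertion.
\end{proof}

\subsection{Large spin fillings of Brieskorn spheres}
A Luttinger surgery on a torus with non-zero Maslov class changes the canonical class \cite{ADK03}. We use this to cancel the effect of two fiber sums. Tori with non-zero Maslov class in Brieskorn Milnor fibers were also studied by Keating \cite{Ke21}.

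\begin{proof}[Proof of Theorem \ref{counter}]
\emph{Step 1: a product region.}
Let $W=\{x^2+y^3+z^r=1\}\subset\C^3$, with the nowhere vanishing holomorphic form $\Omega=dz\wedge dy/x$. Choose a pair of pants $Q$ in the $z$-plane containing no $r$-th root of unity, such that each of its inner boundary circles $\gamma_1,\gamma_2$ encloses six roots. Its outer boundary $\gamma_3$ encloses twelve roots, so at least one root lies outside. We orient all three circles counterclockwise.

Near $Q$, the function $u=(1-z^r)^{1/6}$ is single-valued. Its winding numbers along $\gamma_1,\gamma_2,\gamma_3$ are $1,1,2$. The substitution $(x,y)=(u^3x_0,u^2y_0)$ identifies the part of $W$ over a neighborhood of $Q$ with a product. The fiber is the punctured torus $A=\{x_0^2+y_0^3=1\}$, and
\[
\Omega=u^{-1}dz\wedge dy_0/x_0.
\]

Choose a smooth function $\beta>0$ of $z$ which equals $|u|^2$ near $Q$ and is constant near infinity. Put
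\[
\varphi=\log\bigl(1+\beta^{-3}|x|^2+\beta^{-2}|y|^2\bigr)+(C'+1)|z|^2,
\]
with $C'$ so large that $C'|z|^2-j\log\beta$ is subharmonic for $j=2,3$. Then $\varphi-|z|^2$ is the logarithm of a sum of log-plurisubharmonic functions. So it is plurisubharmonic, and it is strictly so in the $(x,y)$ directions. Hence $\varphi$ is strictly plurisubharmonic. Over $Q$, it is the sum of a function of $z$ and a function on $A$.

Take a regularized maximum of $\varphi$ and a steep affine function of $|x|^2+|y|^2+|z|^2$. This gives a strictly plurisubharmonic function which equals $\varphi$ on any prescribed compact set and is standard near infinity. A large sublevel set in $W$ is the Milnor fiber $M$, as a Stein filling of the link. Its symplectic form $\om$ is a product on a compact part of $Q\times A$ as large as we wish. Recall that $M$ is simply connected and $H_3(M)=0$.

\emph{Step 2: three tori.}
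Take $a\subset A$ to be a closed geodesic of the flat metric $|dy_0/x_0|$, and let $b\subset A$ meet it once. The tori $T_i=\gamma_i\times a$ are Lagrangian, and $N=Q\times a$ is a homology from $T_1+T_2$ to $T_3$.

For $i=1,2$, take an arc from a root inside $\gamma_i$ to a root outside $\gamma_3$. We require that it cross $\gamma_i$ and $\gamma_3$ once each, and miss the remaining circle and the other roots. The points $(u^3x_0,u^2y_0,z)$, with $z$ on the arc and $(x_0,y_0)\in b$, form a sphere. It meets $T_i$ once and misses $T_{3-i}$. Thus $[T_1]$ and $[T_2]$ are linearly independent in $H_2(M;\R)$.

Choose disjoint neighborhoods $\nu T_i=T^2\times D^2$ with product Darboux coordinates $(q_1,q_2,p_1,p_2)$. Let $\tau_i$ be the trivialization of the canonical bundle over $\nu T_i$ with $\tau_i(\partial_{q_1},\partial_{q_2})=1$. Let $\gamma_i',a_i'\subset\partial\nu T_i$ be the push-offs with $p$ constant, and let $\mu_i$ be the positively oriented meridian. A trivialization over $\partial\nu T_i$ is determined up to homotopy by its three degrees relative to $\tau_i$ along $(\gamma_i',a_i',\mu_i)$. The formula for $\Omega$ shows that its degrees are $(0,0,0)$ for $i=1,2$ and $(-1,0,0)$ for $i=3$.

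Let $M_0=M\setminus\bigcup\nu T_i$, and let $f:M_0\to S^1$ be a map dual to the hypersurface $N\cap M_0$. It has degree zero on the push-offs. Replacing $f$ by $f^{-1}$ if necessary, its degrees on $\mu_1,\mu_2,\mu_3$ are $-1,-1,1$. So the trivialization $\Omega_n=f^n\Omega$ over $M_0$ has degrees
\begin{equation}\label{degrees}
(0,0,-n)\ \text{ on }\partial\nu T_1\text{ and }\partial\nu T_2,\qquad(-1,0,n)\ \text{ on }\partial\nu T_3.
\end{equation}

\emph{Step 3: Luttinger surgery.}
Let $M'$ be obtained from $M$ by the Luttinger surgery on $T_3$ whose new meridian is $\mu_3+n\gamma_3'$. The regluing map translates each torus $\{p=\text{const}\}$ \cite{ADK03}, so it preserves $\tau_3$ up to homotopy. By \eqref{degrees}, $\Omega_n$ has degree zero on the new meridian. Hence it extends over the reglued $T^2\times D^2$.

We claim that $[T_1]$ and $[T_2]$ remain independent in $H_2(M';\R)$. Put $R=\mu_3\times a_3'$ and $R'=\mu_3\times\gamma_3'$. In $H_2(M\setminus\nu T_3;\R)$, we have $[\gamma_3'\times a_3']=[T_1]+[T_2]$, and $[R],[R']$ are independent because $H_3(M)=0$. A relation $\alpha_1[T_1]+\alpha_2[T_2]=0$ in $M'$ means that
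\[
\alpha_1[T_1]+\alpha_2[T_2]=s\bigl([R]+n[T_1]+n[T_2]\bigr)+s'[R']
\]
in $M\setminus\nu T_3$ for some $s,s'$. Mapping to $H_2(M;\R)$ gives $\alpha_1=\alpha_2=sn$. Then $s[R]+s'[R']=0$, so $s=0$. This proves the claim.

\emph{Step 4: fiber sums.}
The boundary of $M'$ is a homology sphere. By the claim, there is a closed $2$-form $\eta$, supported in the interior, which equals $dq_1\wedge dq_2$ near $T_1$ and $T_2$. Add a small positive multiple of $\eta$ to the symplectic form. Then $T_1$ and $T_2$ become symplectic, with their given orientations. Near them the form still has constant coefficients. After a shear of $q$ by a linear function of $p$, it is a product form on $T^2\times D^2$, and $\tau_i$ is homotopic to the product trivialization.

Let $M_n$ be the symplectic sum \cite{Go95} of $M'$ with two copies of $E(n)$. We identify $T_1$ and $T_2$ with regular fibers $F$, and the tori $\{p=\text{const}\}$ with nearby fibers. The canonical bundle of $E(n)$ has a trivialization away from $F$ which has the form $\zeta^{n-2}d\zeta\wedge d\theta$ near $F$, up to homotopy. Here $\zeta$ is a coordinate on the base and $d\theta$ is translation invariant on the fibers. The gluing map is isotopic to $\zeta\mapsto1/\zeta$, which turns this into $-\zeta^{-n}d\zeta\wedge d\theta$. Its degrees are $(0,0,-n)$, as in \eqref{degrees}. Thus $\Omega_n$ extends over $M_n$. So $c_1(M_n)=0$, and $\s_\om$ is spin.

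All modifications took place in the interior, so $M_n$ is a strong filling of the same contact manifold.

\emph{Step 5: topology.}
The complement of a fiber in $E(n)$ is simply connected. Hence $\pi_1(M_n)$ is a quotient of $\pi_1(M_0)$ in which $\mu_1,\mu_2,\gamma_1',\gamma_2'$ are trivial. A pair of pants in $N$ shows that $\gamma_3'$ is trivial too, and the Luttinger relation then kills $\mu_3$. The three meridians normally generate $\pi_1(M_0)$, so $\pi_1(M_n)=1$.

Finally, $\chi(M_n)=\chi(M)+24n$ and $\sigma(M_n)=\sigma(M)-16n$. Therefore $b^+(M_n)=b^+(M)+4n$.
\end{proof}

\end{document}
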